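\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,latexsym}

\makeatletter
\renewcommand{\subsubsection}{\@startsection{subsubsection}{3}{0mm}{1.5ex}{-0.3em}{\normalfont\normalsize\itshape}}
\makeatother
\newcommand{\proof}{\noindent{\it Proof.}\quad}
\newcommand{\hB}{\hspace*{\fill}$\Box$\par\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\rank}{\operatorname{rank}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
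\newtheorem{ddd}[prop]{Definition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{kor}[prop]{Corollary}

\title{Poles of Eisenstein series and the rigidity\\ of Weyl's law for cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction and statement of the results}

\subsection{Introduction}

\subsubsection{}
Bunke and Olbrich \cite{BO} continued the Eisenstein series of geometrically finite groups meromorphically, as a step towards the spectral decomposition of the quotient; see also \cite{GM}. The next question is how the spectrum is shared between the Eisenstein series and the square integrable eigenfunctions. A geometrically finite hyperbolic surface of infinite area has only finitely many eigenvalues \cite{LP82}. In finite area the question goes back to Selberg.

\subsubsection{}
Let $\Gamma\subset G:=PSL(2,\R)$ be discrete and cofinite, but not cocompact. Let $N_\Gamma(T)$ count the $L^2$-eigenvalues $\le T^2$ of the Laplacian on $X:=\Gamma\backslash\HH$. Let $P_\Gamma(T)$ count the poles of the determinant of the scattering matrix in $|s|\le T$. The trace formula determines only a combination of the two (\cite{Se}, \cite{Iw}, Sec.~11.1, \cite{Mu}):
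\begin{equation}\label{weyl}
2N_\Gamma(T)+P_\Gamma(T)\sim \frac{\vol(X)}{2\pi}\,T^2\ .
\end{equation}
For congruence groups Selberg showed that $P_\Gamma$ is negligible, so that the cusp forms alone obey Weyl's law. Since the work of Phillips and Sarnak \cite{PS} one expects that only arithmetic groups have this property, see \cite{Sa86}, \cite{Sa03}.

\subsubsection{}
The results of Phillips and Sarnak \cite{PS}, Wolpert \cite{Wo94}, Judge \cite{Ju} and Luo \cite{Lu} on the scarcity of cusp forms in families of hyperbolic surfaces depend on unproved bounds for multiplicities of eigenvalues. Unconditional results are known for generic metrics of variable curvature, by Colin de Verdi\`ere \cite{CdV}, and for generic hyperbolic triangles with a cusp, by Hillairet and Judge \cite{HJ}. A generic triangle does not generate a discrete group.

\subsubsection{}
There are only countably many arithmetic groups up to conjugacy. So the conjecture predicts a rigidity: Weyl's law should hold on no curve of groups at all. A theorem about generic points of Teichm\"uller space does not address this prediction, because its exceptional set may contain hypersurfaces. Indeed, computations indicate that individual cusp forms do survive on subvarieties of positive dimension \cite{FL}.

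In this paper we prove the predicted countability for reflection groups (Theorem \ref{polygons}). We also show that Weyl's law fails almost everywhere in every algebraic family of punctured Riemann surfaces that degenerates, whatever its dimension and its symmetries (Theorem \ref{algebraic}). Both results follow from a theorem on analytic curves of groups (Theorem \ref{main}). We make no assumption on multiplicities.

\subsubsection{}
The proof gives the deformation parameter a complex value. The Eisenstein series then converges in a sector. Just beyond the edge of this sector it is governed by a single closed geodesic, and we find $cT^2$ poles there. A subharmonic counting function carries them back to real parameters.

Several ideas are borrowed. The use of one complex parameter value together with potential theory to bound resonances from below is due to Christiansen \cite{Ch} and rests on work of Lelong, see \cite{LG}, \cite{BCHP}. A lattice of resonances attached to one hyperbolic orbit is familiar from obstacle scattering \cite{Ge}. Maximally stretched geodesics, and the fact that they do not cross, come from Thurston \cite{Th}, see also \cite{GK}. The treatment of cusp forms by analytic branches of the pseudo-Laplacian follows \cite{CdV}, \cite{PS}, \cite{HJ}.

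\subsubsection{}
We do not obtain countability for all Fuchsian groups. The curves which we cannot treat are those that stretch, at every point, a lamination with a non-closed leaf (Proposition \ref{lam}). The method also does not name a specific group for which Weyl's law fails.

\subsection{Deficient groups and isolated deformations}

\subsubsection{}
All Fuchsian groups in this paper are cofinite and have a cusp. Torsion is allowed.

\begin{ddd}
The group $\Gamma$ is called deficient if
$$\limsup_{T\to\infty}T^{-2}N_\Gamma(T)<\frac{\vol(X)}{4\pi}\ .$$
\end{ddd}
By (\ref{weyl}) this means that $P_\Gamma(T)\ge cT^2$ for some $c>0$ and all large $T$.

\subsubsection{}
A family of groups is a real analytic map $\theta\mapsto\rho_\theta\in{\rm Hom}(\Gamma,G)$ on a connected manifold, where each $\rho_\theta$ is an isomorphism onto a cofinite Fuchsian group $\Gamma_\theta$ and preserves parabolic elements. If the manifold is an interval, we speak of a curve. A dot denotes $d/d\theta$.

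For hyperbolic $\gamma\in\Gamma$ let $L_\gamma(\theta)$ be the translation length of $\rho_\theta(\gamma)$. At a parameter $\theta_0$ of a curve we put
$$\beta:=\sup_\gamma\frac{\dot L_\gamma(\theta_0)}{L_\gamma(\theta_0)}\ ,\qquad
\cost(\gamma):=\beta L_\gamma(\theta_0)-\dot L_\gamma(\theta_0)\ge 0\ .$$
The number $\beta$ is finite. It is the Thurston norm of the tangent vector.

\begin{ddd}\label{iso}
The curve is called isolated at $\theta_0$ if $\beta>0$ and if, for some $c>0$, only finitely many primitive hyperbolic conjugacy classes have cost less than $c$.
\end{ddd}
This is a condition on one tangent vector. It is inherited by subgroups of finite index.

\subsection{Description of the main results}

\subsubsection{}
\begin{theorem}\label{main}
If a curve of groups is isolated at one parameter, then $\Gamma_\theta$ is deficient for all but countably many $\theta$.
\end{theorem}

\subsubsection{}
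By a Coxeter polygon we mean a hyperbolic polygon $\Omega$ of finite area with at least one ideal vertex, whose other angles are of the form $\pi/m$ with integers $m\ge2$. The reflections in its sides generate a discrete group. Let $\Gamma_\Omega$ be the orientation preserving subgroup. Polygons with $n$ vertices and given angles depend on $n-3$ real parameters.

\begin{theorem}\label{polygons}
For all but countably many isometry classes of Coxeter polygons the group $\Gamma_\Omega$ is deficient, and the number $N_\Omega(T)$ of Neumann eigenvalues $\le T^2$ of $\Omega$ satisfies
$$\limsup_{T\to\infty}T^{-2}N_\Omega(T)<\frac{\vol(\Omega)}{4\pi}\ .$$
\end{theorem}
For ideal polygons this says the following. Up to M\"obius transformations there are at most countably many finite sets $S\subset\R\cup\{\infty\}$ such that the cusp forms of the hyperbolic surface $\mathbb{P}^1(\C)\setminus S$ obey Weyl's law.

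\subsubsection{}
We call a punctured Riemann surface deficient if its uniformizing group is.

\begin{theorem}\label{algebraic}
Consider an algebraic family of hyperbolic Riemann surfaces of genus $g$ with $n\ge1$ punctures over a smooth connected complex variety $B$. If the image of $B$ in the moduli space $\mathcal{M}_{g,n}$ is not relatively compact, then almost every fibre is deficient.
\end{theorem}
The base may be a curve. If $g\le1$, the hypothesis holds for every family that is not isotrivial. This has the following consequence.

\begin{kor}\label{galois}
Let $Y$ be a smooth affine hyperbolic curve over $\C$ of genus at most one. If Weyl's law for cusp forms holds on $Y^\sigma$ for all $\sigma\in{\rm Aut}(\C)$, then $Y$ can be defined over $\overline{\Q}$.
\end{kor}

\subsubsection{}
Section \ref{s2} reduces Theorem \ref{main} to a lower bound for the number of poles at one complex parameter. Section \ref{s3} writes the Eisenstein series as a sum over words and estimates its terms. Section \ref{s4} finds the poles. In Section \ref{s5} we verify Definition \ref{iso} for the two classes of families. The letters $c,C$ denote positive constants which may change from line to line.

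\section{Some analytic tools}\label{s2}

\subsection{Cusp forms in families}

\subsubsection{}
We consider a family near $\theta=0$, with $\rho_0={\rm id}$. Let $z_0\in\HH$ have trivial stabilizer, and let $z(\theta)\in\HH$ be analytic with $z(0)=z_0$.

\begin{lem}\label{metrics}
For small $\theta$ there are $\rho_\theta$-equivariant diffeomorphisms $f_\theta$ of $\HH$ with $f_\theta(z_0)=z(\theta)$ and the following property. The pulled back metrics on $X$ do not depend on $\theta$ near $z_0$ and outside a compact set, and their coefficients extend holomorphically, in the uniform norm, to small complex $\theta$.
\end{lem}
\proof
Realize $\HH$ as the hyperboloid in $\R^{2,1}$. Cover $X$ by finitely many sets $\Gamma_i\backslash U_i$, where $U_i$ is a small ball or horoball with stabilizer $\Gamma_i$. Take a subordinate partition of unity, one member of which equals $1$ near $z_0$. There are analytic $h_i(\theta)\in G$ with $h_i(0)=1$ and $\rho_\theta(\gamma)=h_i(\theta)\gamma h_i(\theta)^{-1}$ for $\gamma\in\Gamma_i$. For the ball about $z_0$ we require $h_i(\theta)z_0=z(\theta)$.

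Average the equivariant maps $\gamma z\mapsto\rho_\theta(\gamma)h_i(\theta)z$, $z\in U_i$, using the partition of unity, and project radially to $\HH$. For small $\theta$ the result is a local diffeomorphism which is isometric near $z_0$ and far out in the cusps. Hence it is a diffeomorphism. All operations are analytic in $\theta$.
\hB

\subsubsection{}
Choose cusp regions $X_1,\dots,X_n$ of the form $\R/\Z\times[Y,\infty)$ on which the metric does not vary and which do not contain $z_0$. Let $H$ be the space of $u\in H^1_{loc}(X)$ with finite Dirichlet integral whose zeroth Fourier coefficient on each $X_i$ is a constant $b_i(u)$. Put $\tilde u:=u-\sum b_i(u)1_{X_i}$. The metrics of Lemma \ref{metrics} define bilinear forms
$$q_\theta(u,v):=\int_X\nabla u\cdot\nabla v\ ,\qquad m_\theta(u,v):=\int_X\tilde u\,\tilde v$$
on $H$ which are holomorphic in $\theta$. The map $u\mapsto\tilde u$ from $H$ to $L^2$ is compact \cite{LP76}.

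The restrictions of these forms to $\{b_1=\dots=b_n=0\}$ define the pseudo-Laplacian $A_\theta$. For real $\theta$ its number of eigenvalues $\le\Lambda$ is asymptotic to $\vol(X)\Lambda/4\pi$ (\cite{CdV}; cone points do not affect this asymptotic).

\subsubsection{}
Fix $\chi_i\in H$ with $b_j(\chi_i)=\delta_{ij}$, and put
$$J_\theta u:=\bigl(q_\theta(u,\chi_i)-m_\theta(A_\theta u,\chi_i)\bigr)_{i=1}^n\ .$$
An eigenfunction of $A_\theta$ is a cusp form if and only if it is killed by $J_\theta$, and every cusp form arises in this way. We set
$$\nu(\Lambda,\theta):=\sum_{\lambda\le\Lambda}\rank\,(J_\theta)_{|\ker(A_\theta-\lambda)}\ .$$
The residual spectrum is finite. So by (\ref{weyl}), for each real $\theta$,
\begin{equation}\label{nuP}
P_{\Gamma_\theta}(T)=2\nu(T^2,\theta)+o(T^2)\ .
\end{equation}

\subsubsection{}
We call a curve cuspidal if none of its members is deficient.

\begin{lem}\label{dich}
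A curve is either cuspidal, or all but countably many of its members are deficient. In the first case there is a sequence $T_i\to\infty$ such that $P_{\Gamma_\theta}(MT_i)=o(T_i^2)$ for every $M>0$ and every real $\theta$ near $0$.
\end{lem}
\proof
On a small compact interval there is an analytic orthonormal basis of eigenfunctions of $A_\theta$ (\cite{Ka}, Ch.~VII). The eigenvalues are analytic functions $\lambda(\theta)$, and the first variation formula gives $|\dot\lambda|\le C\lambda$. For each of the distinct functions $\lambda$ let $r(\lambda)$ be the generic rank of $J_\theta$ on the span of the basis vectors belonging to it. Put
$$\bar\nu(\Lambda,\theta):=\sum_{\lambda(\theta)\le\Lambda}r(\lambda)\ .$$
Then $\nu\le\bar\nu$. Equality holds for all $\Lambda$ unless $\theta$ is one of the countably many points where two branches cross or a rank drops. Moreover $\bar\nu(\Lambda,\theta)\le\bar\nu(C\Lambda,\theta')$ for all $\theta,\theta'$ in the interval.

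Thus the condition $\liminf\bar\nu(\Lambda,\theta)/\Lambda=0$ does not depend on $\theta$. By (\ref{nuP}) this proves the alternative on the interval. Overlapping intervals are in the same case, so the alternative holds globally.

In the cuspidal case choose $\Lambda_i\to\infty$ with $\bar\nu(\Lambda_i,0)=o(\Lambda_i)$. Then choose $T_i\to\infty$ with $\bar\nu(\Lambda_i,0)=o(T_i^2)$ and $T_i^2=o(\Lambda_i)$, and use (\ref{nuP}).
\hB

\subsubsection{}
\begin{lem}\label{several}
Consider a family over a connected real analytic manifold $V$.
\begin{enumerate}
\item If one member is deficient, then almost every member is.
\item If the members are not deficient for uncountably many parameters, then $V$ contains a non-constant cuspidal curve.
\end{enumerate}
\end{lem}
\proof
For 1.\ we apply Lemma \ref{dich} to the segments issuing from a deficient point in a convex chart. The deficient points form a Borel set, so by Fubini's theorem they have full measure in the chart. Now we use that $V$ is connected.

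For 2.\ we may assume that $V$ is a small ball to which Lemma \ref{metrics} applies. Let $\Lambda$ be rational, and let $U\subset V$ be a ball with rational centre and radius on which $\Lambda$ is not an eigenvalue of $A_\theta$. The spectral projection $\Pi_\theta$ for $[0,\Lambda]$ is analytic on $U$. By Vandermonde's determinant $\nu(\Lambda,\theta)$ is the rank of the map $(J_\theta A_\theta^j\Pi_\theta)_{0\le j<\rank\Pi_\theta}$. Hence the sets $\{\theta\in U\mid\nu(\Lambda,\theta)\le r\}$ form a countable collection of analytic sets.

Let $p$ be a point which is not deficient. The ring of analytic germs at $p$ is Noetherian. So among the members of the collection that contain $p$ there is a finite intersection $Z_p$ whose germ at $p$ lies in the germs of all of them. There are countably many finite intersections, and each has countably many isolated points. We can therefore choose $p$ such that it is not isolated in $Z_p$.

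The curve selection lemma gives a non-constant analytic curve which starts at $p$ and lies in $Z_p$ for small $\theta\ge0$. On this curve, for each rational $\Lambda$ which is not an eigenvalue at $p$, we have $\nu(\Lambda,\theta)\le\nu(\Lambda,0)$ for small $\theta\ge0$. It follows that $\bar\nu(\cdot,0)=\nu(\cdot,0)$. By the proof of Lemma \ref{dich} the curve is cuspidal.
\hB

\subsection{Complex parameters}

\subsubsection{}
We now consider a curve. We may assume that the first cusp is $\infty$, that it has width one, and that $\rho_\theta$ is the identity on $\Gamma_\infty$. Put
$$E(s,\theta):=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\bigl(\Imm\rho_\theta(\gamma)z(\theta)\bigr)^s\ .$$
By $\DD\subset\C$ we denote a disc about $0$, which we shrink when necessary.

\begin{lem}\label{mero}
The function $E$ extends meromorphically to a neighbourhood of $\C\times\overline{\DD}$ and is holomorphic near $[2,\infty)\times\overline{\DD}$. Over each $\theta\in\overline{\DD}$ its polar divisor $\cP$ has at most $Cr^2$ points with $|s|\le r$, counted with multiplicity. Here $r\ge2$, and $C$ does not depend on $\theta$.
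\end{lem}
\proof
Consider on $H$ the holomorphic Fredholm family of forms
$$B_{s,\theta}(u,v):=q_\theta(u,v)+s(s-1)\,m_\theta(u,v)+\frac{s-1}{Y}\sum_ib_i(u)b_i(v)\ .$$
For real $s\ge2$ and $\theta\in\overline\DD$ we have $\Ree B_{s,\theta}(u,\bar u)\ge\frac14(q_0+s^2m_0)(u,\bar u)$. So $B_{s,\theta}$ is invertible there, and its inverse is meromorphic in $(s,\theta)$.

For real $\theta$ the Eisenstein series has the zeroth Fourier coefficients $\delta_{i1}y^s+\varphi_i(s)y^{1-s}$. If we freeze them at the height $Y$, we get an element $u\in H$. Green's formula gives
$$B_{s,\theta}(u,v)=(2s-1)Y^{s-1}b_1(v)\ .$$
By interior regularity we can evaluate the solution of this equation at $z_0$. This yields the continuation.

The trace inequality shows that $\Ree B_{s,\theta}\ge\frac14q_0-C_1r^2m_0$ for $|s|\le4r$. Let $\Pi$ be the projection onto the eigenfunctions of $(q_0,m_0)$ on $H$ with eigenvalue at most $8C_1r^2$. It has rank $O(r^2)$. Put $Q:=2C_1r^2\Pi$. Then $\Ree(B_{s,\theta}+Q)\ge C_1r^2m_0$. Hence
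$$\Delta(s,\theta):=\det\bigl(1-Q(B_{s,\theta}+Q)^{-1}\Pi\bigr)$$
is holomorphic and bounded by $e^{Cr^2}$ for $|s|\le4r$, and $\Delta E$ is holomorphic. The number $\Delta(r,\theta)^{-1}=\det(1+QB_{r,\theta}^{-1}\Pi)$ is bounded by $e^{Cr^2}$ as well. Jensen's formula on $|s-r|\le3r$ gives the assertion.
\hB

\subsubsection{}
\begin{prop}\label{transfer}
Let the curve be cuspidal, and let $\theta_*\in\DD$ with $\Imm\theta_*>0$. Then $E(\cdot,\theta_*)$ has $o(T_i^2)$ poles in $|s|\le T_i/3$, where $T_i$ is the sequence of Lemma \ref{dich}.
\end{prop}
\proof
Define
$$n(r,\theta):=\sum_{(s,\theta)\in\cP}\log^+\frac{r}{|s-2|}\ .$$
By Lemma \ref{mero} this function is continuous, and $n(r,\theta)\le Cr^2$ for all $r>0$.

The points of indeterminacy of $E$ are isolated. So for all but countably many real $\theta$ the fibre of $\cP$ is the polar divisor of $E(\cdot,\theta)$. With finitely many exceptions, a pole of an Eisenstein series is a pole of at least the same order of the scattering determinant. This follows from the functional equation and Cramer's rule. Lemma \ref{dich} and Lemma \ref{mero} therefore give
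\begin{equation}\label{realsmall}
n(MT_i,\theta)=o(T_i^2)\qquad\mbox{for all $M$ and almost all real $\theta\in\DD$.}
\end{equation}

Fix $A>0$. Let $h$ be the bounded harmonic function on the upper half of $\DD$ which equals $-A$ on the semicircle and a constant $A'$ on the diameter. We choose $A'$ such that $h(\theta_*)=0$. The function
$$\max\bigl(0,\ \log T_i+h(\theta)-\log|s-2|\bigr)$$
is plurisubharmonic near $\cP$ and vanishes for large $|s|$. Its sum over the fibres of $\cP$ is $n(T_ie^{h(\theta)},\theta)$. This sum is bounded and continuous, and it is subharmonic off a discrete set of branch values. Hence it is subharmonic. If $\varpi$ is the harmonic measure at $\theta_*$, we get
$$n(T_i,\theta_*)\le Ce^{-2A}T_i^2+\int_{\DD\cap\R}n(e^{A'}T_i,\theta)\,d\varpi(\theta)\ .$$
The integral is $o(T_i^2)$ by (\ref{realsmall}) and dominated convergence. Since $A$ is arbitrary, $n(T_i,\theta_*)=o(T_i^2)$.
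\hB

\section{Geodesics and words}\label{s3}

\subsection{The coding}

\subsubsection{}
We use cutting sequences, as in \cite{Sr} for the modular surface. Let $\Gamma'\subset\Gamma$ be torsion-free of finite index. Fix an ideal triangulation of $X':=\Gamma'\backslash\HH$ and lift it to $\HH$. The vertices move analytically with $\theta$.

When a path crosses an edge, we use the upper half-plane coordinate $x$ in which this edge is $(0,\infty)$ and the triangle ahead is $(-1,0,\infty)$. The path leaves this triangle by a turn of one of two kinds, through $(-1,\infty)$ or through $(-1,0)$. Accordingly, the coordinate of the next crossing is given by
$$x'=t(x+1)\qquad\mbox{or}\qquad 1/x'=t^{-1}(1/x+1)\ .$$
Here $t=t(\theta)>0$ belongs to a finite set of analytic functions, the exponentials of the shear coordinates. The vertex behind the new edge is at $x'=t$.

\subsubsection{}
A state consists of an edge of $X'$, a direction of crossing, and a kind of turn. To a state of the first kind we attach the coordinate $x$, and to one of the second kind the coordinate $1/x$. A letter $a$ is a state followed by $n_a\ge1$ turns of its kind. It ends in the state given by the last crossing and the other kind. In the attached coordinates it acts by
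$$g_a(x)=\frac{b_a}{x+p_a}\ .$$
Here $p_a=1+\dots$ is a sum of $n_a$ terms. These terms and $b_a$ are products of consecutive factors $t^{\pm1}$. The turns of $a$ go around a cusp, and the product over a full circuit is one because $\rho_\theta$ preserves parabolic elements. So only finitely many different functions occur as such products.

Let $D$ be the disc with diameter $[-\frac12,M]$, where $M$ is large. For $\theta$ in a small disc $\DD$ we have $\Ree p_a\ge1$ and $|p_a|\asymp n_a$. All $g_a$ map $D$ into one compact subset of $D$, which we may assume to contain the points $t^{\pm1}$. Using principal branches we put
$$\tau_a(x):=2\log(x+p_a)-\log b_a\ ,$$
so that $e^{-\tau_a}=-g_a'$.

\subsubsection{}
A word $w=a_1\cdots a_N$, $N\ge1$, is a sequence of letters with matching states. We set
$$g_w:=g_{a_N}\circ\dots\circ g_{a_1}\ ,\quad \tau_w(x):=\sum_j\tau_{a_j}(g_{a_1\cdots a_{j-1}}x)\ ,\quad |w|:=\sum_j(1+\log n_{a_j})\ .$$
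There are at most $e^{CR}$ words with $|w|\le R$. By the Schwarz lemma there is $\vartheta<1$ such that, uniformly for $x\in D$ and $\theta\in\DD$,
\begin{equation}\label{dist}
|g_w'|\le C\vartheta^N\ ,\quad|\tau_w'|\le C\ ,\quad\tau_a=2\log n_a+O(1)\ ,\quad\Ree\tau_w\ge c|w|-C\ .
\end{equation}
The last estimate is a combination of the first and the third.

A word is closed if it ends in its initial state. Closed words up to rotation correspond to oriented closed geodesics of $X'$, and primitive words to primitive geodesics. The length of the geodesic is the value of $\tau_w$ at the fixed point of $g_w$ in $D$. In particular it is holomorphic on $\DD$, and $|\dot L_\gamma|\le CL_\gamma$ at $\theta=0$. Since the geodesic flow is transitive, any two states are joined by a word.

\subsubsection{}\label{series}
For a word $w$ let $x_w(\theta)$ be the coordinate of the vertex behind its first edge. We say that $w$ starts at the cusp if this vertex belongs to $\Gamma\infty$. In that case let $e^{-h_w(\theta)}$ be the diameter, in the same coordinate, of the translate of the horoball $\{\Imm z>1\}$ at this vertex. Otherwise let $h_w:=0$. Both $x_w$ and $h_w$ depend only on the initial state.

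Suppose that $z_0$ lies in the interior of a triangle. Each vertex which does not belong to this triangle lies behind the first edge of a unique path without backtracking that ends by entering the triangle. Let $\cW$ be the set of words that start at the cusp and end by entering the image of this triangle in $X'$. Apart from at most six exponential functions of $s$, which we ignore from now on, we have
\begin{equation}\label{Ew}
E(s,\theta)=\sum_{w\in\cW}e^{-s\ell_w(\theta)}\ ,\qquad \ell_w:=h_w+\tau_w(x_w)-\log P(g_wx_w)\ .
\end{equation}
Here $P(x)=|\Imm z|/|x-z|^2$ is the Poisson kernel of $z=z(\theta)$ in the coordinate of the final state.

The function $\log P$ is analytic in $(x,\theta)$ near $[0,M]\times\{0\}$. By Cauchy's estimate $g_wx_w$ lies within $O(|\theta|)$ of $[0,M]$. So, after shrinking $\DD$, the last term of $\ell_w$ is holomorphic and uniformly bounded. By (\ref{dist}) and the identity theorem, (\ref{Ew}) holds for all $\theta\in\DD$ if $s$ is real and large.

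\subsection{The cost of a word}

\subsubsection{}
Assume that $\beta>0$ at $\theta=0$. For a holomorphic function $R$ on $\DD$ we write $\cost(R):=\beta R(0)-\dot R(0)$. For a word we put
$$c(w):=\cost\bigl(h_w+\tau_w(x_w)\bigr)\ .$$
If two holomorphic functions $x,x':\DD\to D$ are at uniform distance $\delta$, then the costs of $\tau_w(x)$ and $\tau_w(x')$ differ by $O(\delta)$. This follows from (\ref{dist}) and Cauchy's estimate. We obtain
\begin{equation}\label{add}
c(vw)=c(v)+c(w)+O(1)\ ,\quad c(a)=2\beta\log n_a+O(1)\ ,\quad c(w)\ge-C\ .
\end{equation}
For the last inequality we close $w$ by one of finitely many words and use that closed geodesics have non-negative cost.

\subsubsection{}
In the rest of this section the curve is isolated at $0$. Let $\gamma_1,\dots,\gamma_{r_0}$ be closed words representing the primitive oriented closed geodesics of $X'$ with cost zero, and let $L_1,\dots,L_{r_0}$ be their lengths. All closed geodesics other than their powers have cost at least some $c>0$.

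Let $N_0$ be twice the largest number of letters of a $\gamma_i$, with $N_0:=1$ if $r_0=0$. By the periodicity theorem of Fine and Wilf \cite{Lo}, a subword of $\gamma_i^\infty$ with $N_0$ letters determines $i$ and its own position modulo the period.

A position in a word $w$ is called regular if the $2N_0+1$ letters centred at it exist and form a subword of some $\gamma_i^\infty$. The defect of $w$ is
$$d(w):=\sum_{j\ {\rm not\ regular}}(1+\log n_{a_j})\ge1\ .$$
There are at most $d(w)$ maximal intervals of regular positions, and each of them is a subword of one $\gamma_i^\infty$. Hence there are integers $k_i\ge0$ such that
\begin{equation}\label{lin}
\tau_w(x)=\sum_ik_iL_i+O(d(w))\qquad\mbox{uniformly on }D\times\DD\ .
\end{equation}

\subsubsection{}
\begin{lem}\label{growth}
We have $c(w)\ge c\,d(w)-C$ for all words $w$. Moreover $r_0\ge1$.
\end{lem}
\proof
We first show that $d$ is bounded on any set of words on which $c$ is bounded. Suppose not. By (\ref{add}) these words use only finitely many letters, and the costs of their initial segments are bounded.

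Let $N\ge N_0$ be given. By the pigeonhole principle one of the words has two irregular positions $j$ and $j'>j+2N$ with the following properties. They are the centres of the same subword of $2N+1$ letters, and the costs of the initial segments ending at $j$ and at $j'$ differ by less than $1/N$. The letters at the positions $j+1,\dots,j'$ form a closed word. Its fixed point is within $O(\vartheta^N)$ of the point reached after $j$ letters. So its geodesic has cost $O(1/N)$. It is not a power of any $\gamma_i$, because of the irregular position. For large $N$ this is a contradiction.

Now fix a large $R$. Cut $w$ from the left into shortest pieces of defect at least $R$, and a remainder. Let $v$ be a piece with last letter $a$. Since $d$ is subadditive, $d(v)\le R+1+\log n_a$. By (\ref{add}) we have $c(v)\ge2\beta\log n_a-C$. By the first step $c(v)$ exceeds twice the error in the first formula of (\ref{add}), if $R$ is large. Hence $c(v)$ minus this error is at least $c\,d(v)$. Summing over the pieces gives the inequality.

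If $r_0=0$, then $d(w)=|w|$. Applying the inequality to powers of closed words we get $\cost(\gamma)\ge cL_\gamma$ for all $\gamma$. This contradicts the definition of $\beta$.
\hB

\subsubsection{}
\begin{lem}\label{prop}
After moving the origin of the parameter slightly, we may assume that $L_i(\theta)=L_i(0)F(\theta)$ for all $i$, with one function $F$.
\end{lem}
\proof
Let $w$ be a closed word whose geodesic is not a power of a $\gamma_i$. Then $d^\circ:=\lim d(w^k)/k\ge1$. We apply Lemma \ref{growth} and (\ref{lin}) to the powers of $w$. This shows that the geodesic has cost at least $cd^\circ$, and that its length is a non-negative combination of the $L_i$ up to a holomorphic error $O(d^\circ)$.

At a small real $\theta_0$ we compute costs with $\max_i\dot L_i(\theta_0)/L_i(\theta_0)$ in place of $\beta$. The geodesic of $w$ then has cost at least $(c-C|\theta_0|)d^\circ$. So this maximum is the Thurston norm at $\theta_0$, the curve is isolated at $\theta_0$, and the geodesics of cost zero are among the $\gamma_i$. Choose $\theta_0$ such that any two of the analytic functions $\dot L_i/L_i$ which agree at $\theta_0$ agree identically.
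\hB

We keep this normalization. Then $F(0)=1$ and $\dot F(0)=\beta$.

\subsection{Choice of the base point}

\subsubsection{}
A block of order $k$ in a word is an occurrence of a power $\gamma_i^k$ which cannot be prolonged by a further copy of $\gamma_i$ on either side. Different blocks overlap in fewer than $N_0$ letters. Let
$$\alpha_i:=\lim_{k\to\infty}\ \inf\{c(w)\mid w\mbox{ starts at the cusp and ends with }\gamma_i^k\}\ .$$
The infimum is non-decreasing in $k$. If $w$ ends with $\gamma_i^k$, then $c(w\gamma_i^n)=c(w)+O(\vartheta^k)$ for all $n$. Hence $\alpha_i$ is finite.

The next lemma selects a geodesic that is reached most cheaply without an earlier long stay near any $\gamma_i$. A block of $\gamma_1$ at the very end of a word will be called terminal.

\begin{lem}\label{first}
After renumbering the $\gamma_i$ there are $k_1$ and $c_0>0$ with the following property. If $w$ starts at the cusp and has both a terminal block and another block of order at least $k_1$, then $c(w)\ge\alpha_1+4c_0$.
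\end{lem}
\proof
Write $j\prec i$ if for every $k$ there is a word $w$ starting at the cusp, with $c(w)\le\alpha_i+1/k$, which ends with a block of $\gamma_i$ and contains another block, of $\gamma_j$, both of order at least $k$. We need an index without predecessor. It suffices to show that $\prec$ has no cycles.

Cut such a word as $w=w'w''$ at the end of the block of $\gamma_j$. Then $c(w')\ge\alpha_j-o(1)$ as $k\to\infty$. Therefore $\tau_{w''}$, evaluated at the fixed point of $\gamma_j$, has cost at most $\alpha_i-\alpha_j+o(1)$. The word $w''$ ends with $\gamma_i^{k-N_0}$ and does not begin with $\gamma_j$.

Along a cycle of $\prec$ we concatenate the words $w''$. We get closed geodesics with cost $o(1)$ which are not powers of any $\gamma_i$. This is impossible.
\hB

\subsubsection{}\label{zeta}
Let $x_i^+\in D$ and $x_i^-\notin\overline D$ be the fixed points of $g_{\gamma_i}$, and put $\zeta_i(x):=(x-x_i^+)/(x-x_i^-)$. Then
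\begin{equation}\label{linear}
\zeta_i(g_{\gamma_i}x)=e^{-L_i}\zeta_i(x)\ ,\qquad\tau_{\gamma_i}(x)=L_i+\log\zeta_i'(g_{\gamma_i}x)-\log\zeta_i'(x)\ .
\end{equation}
In the coordinate $\zeta_1$ the axis of $\gamma_1$ runs from $0$ to $\infty$. We choose $z_0$ on this axis, with trivial stabilizer, inside the triangle that is entered at the end of the word $\gamma_1$. Let $y_0$ be its height in the coordinate $\zeta_1$.

For a constant $K\ge0$ we let $z(\theta)$ be the point on the axis with height $y(\theta):=y_0e^{K\theta}$. In the final state of $\gamma_1$ we then have
\begin{equation}\label{poisson}
-\log P(x)=\log\bigl(y+\zeta_1(x)^2/y\bigr)-\log\zeta_1'(x)\ .
\end{equation}
A large speed $K$ penalizes all geodesics that do not arrive along $\gamma_1$.

\begin{lem}\label{speed}
There are $K$, $k_1$, $\alpha\in\R$ and a word $w_0\in\cW$ ending with $\gamma_1$ such that
\begin{enumerate}
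\item $\cost(\ell_w)\ge\alpha+c_0$ if $w\in\cW$ has a non-terminal block of order at least $k_1$,
\item $\cost(\ell_w)\le\alpha-c_0$ if $w=w_0\gamma_1^n$ with $n$ large.
\end{enumerate}
\end{lem}
\proof
The number $\ell_w$ is the signed distance from a horoball to $z(\theta)$. Let $\phi_w$ be the angle at $z_0$ between $\gamma_1$ and the geodesic arriving from this horoball. The first variation formula gives
$$\cost(\ell_w)=c(w)+e_w-K\cos\phi_w\ ,$$
where $e_w$ is the cost of $-\log P(g_wx_w)$ for $K=0$. The numbers $e_w$ are bounded. They tend uniformly to a limit $e_\infty$ as the order of the terminal block grows. We enlarge $k_1$ such that $|e_w-e_\infty|\le c_0$ if $w$ ends with $\gamma_1^{k_1}$, and put $\alpha:=\alpha_1+e_\infty-K+2c_0$.

If $w$ ends with $\gamma_1^{k_1}$, then 1.\ follows from Lemma \ref{first}. For all other $w$ the angle $\phi_w$ is bounded away from zero, because a geodesic arriving at a small angle shares a long cutting sequence with $\gamma_1$. Since $c(w)\ge-C$, assertion 1.\ holds for these words if $K$ is large.

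For 2.\ take $w_0$ with a terminal block of very large order and with $c(w_0)\le\alpha_1+c_0/2$.
\hB

\subsubsection{}
We now fix $K$ and a disc $\DD$ suitable for this base point. For small $\eta>0$ put
$$\theta_*:=i\eta\ ,\qquad\omega:=i\,\frac{|F(\theta_*)|}{F(\theta_*)}\ ,\qquad\kappa(w):=\Ree\bigl(\omega\,\ell_w(\theta_*)\bigr)\ .$$
The numbers $\omega L_i(\theta_*)$ are purely imaginary. The ray through $\omega$ is the edge of the sector of convergence mentioned in the introduction.

\begin{lem}\label{kappa}
If $\eta$ is small, then there is $c_1>0$ such that
\begin{enumerate}
\item $\kappa(w)\ge c_1d(w)-C$ and $\Ree\ell_w(\theta_*)\ge c_1d(w)-C$ for all $w\in\cW$,
\item $\kappa(w)\ge\eta\alpha+c_1d(w)$ if $w$ has a non-terminal block of order at least $k_1$,
\item $\kappa(w_0\gamma_1^n)\le\eta\alpha$ for large $n$.
\end{enumerate}
\end{lem}
\proof
By (\ref{lin}) and Lemma \ref{prop}, $\ell_w$ is a real multiple of $F$ plus a function $R=O(d(w))$ which is real on the real axis. The multiple of $F$ contributes neither to $\kappa$ nor to the cost. Since $\omega=i+\beta\eta+O(\eta^2)$, Taylor's formula for $R$ gives
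$$\kappa(w)=\eta\cost(\ell_w)+O(\eta^2d(w))\ .$$
Assertion 1.\ follows from Lemma \ref{growth} and (\ref{dist}). For the words in 2.\ we have
$$\cost(\ell_w)-\alpha\ge\max\bigl(c_0,\ c\,d(w)-C\bigr)\ge c'd(w)\ .$$
For 3.\ we use that $d(w_0\gamma_1^n)$ is bounded.
\hB

We fix such an $\eta$. For real $\theta$ a parabolic fixed point is not a hyperbolic one. By avoiding countably many values of $\eta$ we can therefore arrange that
\begin{equation}\label{nonzero}
\zeta_1(g_wx_w)\ne0\quad\mbox{at $\theta_*$, for all words $w$ ending with $\gamma_1$.}
\end{equation}

\section{Poles beyond the edge of convergence}\label{s4}

\subsection{Resummation}

\subsubsection{}
In this section all quantities are evaluated at $\theta_*$, and we write $E(s):=E(s,\theta_*)$. Our goal is the following.

\begin{prop}\label{poles}
There is $c>0$ such that $E(s)$ has at least $cT^2$ poles in $|s|\le T$ for all large $T$.
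\end{prop}

Together with Proposition \ref{transfer} it shows that an isolated curve is not cuspidal. Theorem \ref{main} then follows from Lemma \ref{dich}.

\subsubsection{}
Let $\varrho>0$ be small. It will be fixed in \ref{estimate}. Choose $k\ge\max(k_1,10N_0)$ such that $g_{\gamma_i}^k(D)\subset\{|\zeta_i|<\varrho\}$ for all $i$. A block is called long if its order is at least $2k$. A word of $\cW$ is called reduced if all its long blocks have order exactly $2k$.

Different blocks overlap in fewer than $N_0$ letters. So inserting or deleting periods in the middle of a long block, while keeping it long, does not affect the other long blocks. Hence each $w\in\cW$ arises in a unique way from a reduced word $u$ by inserting $n_1,\dots,n_r\ge0$ periods in the middle of its $r$ long blocks. Let $E_u(s)$ be the sum of $e^{-s\ell_w}$ over these $w$.

For reduced $u$ we have $r\le d(u)$ and $|u|\le C_kd(u)$. In particular there are at most $e^{C_kR}$ reduced words with defect at most $R$.

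\subsubsection{}
Let $r\ge1$. Cut $u=u_0u_1\cdots u_r$ at the middles of its long blocks, and let these be blocks of $\gamma_{i_1},\dots,\gamma_{i_r}$. We use the coordinates $\zeta_{i_j}$ at the cuts. By (\ref{linear}) we have
$$\ell_w=\sigma_0+\sum_{j=1}^r\bigl(n_jL_{i_j}+\sigma_j(e^{-n_jL_{i_j}}\xi_j)\bigr)\ ,\qquad\xi_{j+1}=G_j(e^{-n_jL_{i_j}}\xi_j)\ .$$
Here $\sigma_0$ and $\xi_1$ are constants determined by $u_0$, and $|\xi_1|<\varrho$. The map $G_j$ is $g_{u_j}$ in the new coordinates. It sends the disc $|\zeta|<2\varrho$ into $|\zeta|<\varrho$. The function $\sigma_j$ is $\tau_{u_j}$, corrected by the terms $\log\zeta_i'$ and, for $j=r$, by $-\log P$. It is holomorphic on $|\zeta|<2\varrho$. By (\ref{dist}) it satisfies $|\sigma_j'|\le C$ there, with $C$ independent of $u$, $k$ and $\varrho$.

Consider the Banach space of power series $f=\sum f_l\zeta^l$ with the norm $\sum|f_l|\varrho^l$. On it we define
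$$(\cL_jf)(\zeta):=e^{-s\sigma_j(\zeta)}f(G_j\zeta)\ ,\qquad\cR_i\zeta^l:=\frac{\zeta^l}{1-e^{-(s+l)L_i}}\ .$$
Summing geometric series we obtain, for large real $s$,
\begin{equation}\label{Eu}
E_u(s)=e^{-s\sigma_0}\bigl(\cR_{i_1}\cL_1\cR_{i_2}\cdots\cL_{r-1}\cR_{i_r}e^{-s\sigma_r}\bigr)(\xi_1)\ .
\end{equation}
The right-hand side is meromorphic on $\C$, with poles in
$$\cS:=\{-l+2\pi im/L_i\mid l,m\in\Z,\ l\ge0,\ 1\le i\le r_0\}\ .$$
This set lies in a union of $r_0$ lattices.

\subsubsection{}\label{estimate}
Let $s$ have distance at least $\delta\le1$ from $\cS$. Then $\|\cR_i\|\le C/\delta$. Cauchy's estimate bounds the norms of $\cL_j$ and of $e^{-s\sigma_j}$ by $2\sup_{|\zeta|<2\varrho}|e^{-s\sigma_j}|$. We compare these suprema with the values that occur in $\ell_u$ and get
$$|E_u(s)|\le(C/\delta)^r\exp\bigl(-\Ree(s\ell_u)+Cr\varrho|s|\bigr)\ .$$
This also holds for $r=0$. We now fix $\varrho$ such that $C\varrho\le c_1/4$ and $2\varrho\le|y|$, and then we fix $k$.

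Since $|\ell_u|\le C_kd(u)$, there is $\epsilon_0>0$ such that for $|\arg(s/\omega)|\le\epsilon_0$
\begin{equation}\label{bound}
|E_u(s)|\le(C/\delta)^{d(u)}\exp\Bigl(-|s|\bigl(\kappa(u)-\tfrac12c_1d(u)\bigr)\Bigr)\ .
\end{equation}
If $s$ is a positive combination of $1$ and $\omega$, then Lemma \ref{kappa},~1., gives the same bound with $c_1d(u)-C$ in place of $\kappa(u)$. Therefore $\sum_uE_u(s)$ converges locally uniformly on the set
$$0\le\arg s\le\arg\omega+\epsilon_0\ ,\qquad|s|\ge C_\delta\ ,\qquad{\rm dist}(s,\cS)\ge\delta\ .$$
For small $\delta$ the $\delta$-discs about $\cS$ form clusters of at most $r_0$ discs. So this set has one unbounded component, and all other components have diameter $O(\delta)$. On the unbounded component the sum equals $E(s)$, by (\ref{Ew}) and the identity theorem.

\subsection{Residues}

\subsubsection{}\label{three}
We divide the reduced words into three classes.

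The words without a long block contribute a function which is holomorphic for $|\arg(s/\omega)|<\epsilon_0$ and large $|s|$, also at the points of $\cS$.

The words with a non-terminal long block contribute
\begin{equation}\label{error}
O\bigl(e^{-|s|(\eta\alpha+c_1/4)}\bigr)
\end{equation}
in this sector, at distance at least $\delta$ from $\cS$. This follows from (\ref{bound}) and Lemma \ref{kappa},~2.

The remaining words have exactly one long block, and it is terminal. We call them principal.

\subsubsection{}
Let $u$ be principal. By (\ref{linear}) and (\ref{poisson}) there are constants $B_u$ and $Z_u$ with
$$\ell_{u\gamma_1^n}=B_u+nL_1+\log(1+Z_ue^{-2nL_1})\ .$$
Here $Z_u=\zeta_1(g_ux_u)^2/y^2$, and $0<|Z_u|\le1/2$ by (\ref{nonzero}) and the choice of $\varrho$. Hence
$$E_u(s)=e^{-sB_u}\sum_{j\ge0}\binom{-s}{j}\frac{Z_u^j}{1-e^{-(s+2j)L_1}}\ .$$
At the point
$$s_{jm}:=-2j+\frac{2\pi im}{L_1}=-2j+t_m\omega\ ,\qquad t_m:=\frac{2\pi m}{|L_1|}\ ,$$
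this function has the residue $L_1^{-1}\binom{-s_{jm}}{j}e^{-s_{jm}B_u}Z_u^j$.

\subsubsection{}
Fix $\delta_0>0$ smaller than a third of the minimal distance between the points $s_{jm}$. If $\delta$ is small enough, then about each $s_{jm}$ there is a circle $C_{jm}$, with radius between $\delta_0/2$ and $\delta_0$, that keeps distance $\delta$ from $\cS$.

Let $0\le j\le\epsilon m$, where $\epsilon>0$ is small and $m$ is large. Then $C_{jm}$ lies in the sector $|\arg(s/\omega)|<\epsilon_0$, and \ref{three} gives
\begin{equation}\label{contour}
\frac{L_1}{2\pi i}\oint_{C_{jm}}E(s)\,ds=\binom{-s_{jm}}{j}\sum_{u\ {\rm principal}}e^{-s_{jm}B_u}Z_u^j+O\bigl(e^{-t_m(\eta\alpha+c_1/8)}\bigr)\ .
\end{equation}
The binomial coefficient has modulus at least one, because $\Imm s_{jm}\ge j$.

\subsubsection{}
We have $\Ree(\omega B_u)=\lim_n\kappa(u\gamma_1^n)\ge c_1d(u)-C$. So this quantity attains a minimum $\kappa_*$, on a finite set $U$ of principal words. By Lemma \ref{kappa}, 2.\ and 3., the words $w_0\gamma_1^n$ with large $n$ come from a principal word, and
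$$\kappa_*\le\eta\alpha\ .$$
There is $c_2>0$ with $\Ree(\omega B_u)\ge\kappa_*+c_2d(u)$ for all principal $u\notin U$. Moreover $|B_u|\le Cd(u)$. So for small $\epsilon$ the words outside $U$ contribute $O(e^{-t_m(\kappa_*+c_2/2)})$ to the sum in (\ref{contour}).

The words in $U$ contribute $e^{-t_m\kappa_*}S(j,m)$, where
$$S(j,m):=\sum_{u\in U}\mu_u^j\chi_u^m\ ,\qquad\mu_u:=Z_ue^{2B_u}\ne0\ ,\qquad|\chi_u|=1\ .$$
If we collect equal pairs $(\mu_u,\chi_u)$, the coefficients are positive integers. Fix $u\in U$. There is a polynomial of degree less than $|U|$ in the shifts of $j$ and $m$ which kills all other pairs, but not $(\mu_u,\chi_u)$. Therefore every square of side $|U|$ in the region $0\le j\le\epsilon m$ contains a lattice point with
$$|S(j,m)|\ge c\,|\mu_u|^j\ge c\,e^{-C\epsilon m}\ .$$
Here $c$ and $C$ do not depend on $\epsilon$.

We fix $\epsilon$ so small that $C\epsilon m\le t_m\min(c_1,c_2)/16$. At the lattice points just found, with $m$ large, the contribution of $U$ then dominates both error terms. So the integral (\ref{contour}) does not vanish, and $E$ has a pole inside $C_{jm}$. These circles bound disjoint discs, and at least $cT^2$ of them lie in $|s|\le T$. This proves Proposition \ref{poles} and Theorem \ref{main}.
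\hB

\section{Isolated deformations}\label{s5}

\subsection{Reflection groups}

\subsubsection{}
We consider a curve with $\beta>0$ at $\theta=0$. The following lemma is a quantitative form of Thurston's observation \cite{Th} that maximally stretched geodesics do not cross.

\begin{lem}\label{cross}
For every $\phi_0>0$ there is $c>0$ with the following property. If the axes of hyperbolic elements $A,B\in\Gamma$ cross at an angle $\phi\in[\phi_0,\pi-\phi_0]$, then $\cost(A)+\cost(B)\ge c$.
\end{lem}
\proof
Lift $A^n$ and $B^n$ to matrices with positive traces $x$ and $y$, and let $z_\pm$ be the trace of $A^nB^{\pm n}$. Then $z_++z_-=xy$ for all $\theta$. At $\theta=0$ we have
$$p_\pm:=\frac{z_\pm}{xy}=\frac12\Bigl(1\pm\cos\phi\,\tanh\frac{nL_A}{2}\tanh\frac{nL_B}{2}\Bigr)\ge\frac{1-\cos\phi_0}{2}\ .$$
Put $e(z):=2(\beta\log z-\dot z/z)$. Since $|\dot L_\gamma|\le CL_\gamma$, an element with large trace $z$ has cost $e(z)+O(1/z)$. Differentiating the trace identity gives
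$$p_+e(z_+)+p_-e(z_-)=e(x)+e(y)+2\beta\,(p_+\log p_++p_-\log p_-)\ .$$
Costs are non-negative and translation lengths are bounded below. Hence
$$n\bigl(\cost(A)+\cost(B)\bigr)\ge-2\beta\,(p_+\log p_++p_-\log p_-)-Ce^{-cn}\ .$$
The first term on the right has a positive lower bound depending on $\phi_0$. We choose $n$ large in terms of $\phi_0$.
\hB

\subsubsection{}
\begin{prop}\label{lam}
Suppose that the curve is not isolated at $0$, and that the $\rho_\theta$ extend to a group $\tilde\Gamma$ of isometries of $\HH$ in which $\Gamma$ is normal. Then there is a compact subset of $\Gamma\backslash G$, invariant under the geodesic flow, which is not a finite union of closed orbits, and such that no two $\tilde\Gamma$-translates of its geodesics cross in $\HH$.
\end{prop}
\proof
There are distinct primitive closed geodesics whose costs tend to zero. By (\ref{add}) their lifts to $X'$ use only finitely many letters. So they stay in a compact set. We take a Hausdorff limit in $\Gamma\backslash G$.

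The cost is invariant under conjugation by $\tilde\Gamma$. Hence Lemma \ref{cross} excludes crossings in the limit. The limit is connected. If it were a finite union of closed orbits, it would be a single one. This is impossible, since a closed orbit has a neighbourhood containing no other complete orbit.
\hB

\subsubsection{}
We now prove Theorem \ref{polygons}. There are countably many choices for the sequence of angles, and we fix one. The corresponding polygons form a real analytic manifold. Suppose that uncountably many of the groups $\Gamma_\Omega$ are not deficient. By Lemma \ref{several} there is a non-constant cuspidal curve of polygons. Some length $L_\gamma$ is not constant on it. After moving the origin and possibly reversing the parameter we have $\beta>0$. By Theorem \ref{main} the curve is not isolated. We apply Proposition \ref{lam}, with $\tilde\Gamma$ the reflection group.

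A geodesic of the resulting set does not cross its mirror images. So it can cross a mirror only at a right angle. It stays in a compact part of the quotient, and therefore it crosses infinitely many mirrors. Between two consecutive crossings it runs in one closed translate of $\Omega$. Thus it is the common perpendicular of two mirrors that meet this translate. Modulo $\Gamma_\Omega$ there are only finitely many such perpendiculars. Each of them is closed, being the axis of the product of the two reflections. This contradicts Proposition \ref{lam}.

The eigenvalues of $\Gamma_\Omega\backslash\HH$ are the Neumann and the Dirichlet eigenvalues of $\Omega$. By domain monotonicity the number of Dirichlet eigenvalues $\le T^2$ is at least $(\vol(\Omega)/4\pi-o(1))T^2$. So the deficit lies in the Neumann spectrum.
\hB

\subsection{Algebraic families}

\subsubsection{}
We prove Theorem \ref{algebraic}. The uniformizing groups form a real analytic family over the universal cover of $B$. By Theorem \ref{main} and Lemma \ref{several} it suffices to find one isolated tangent vector.

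By stable reduction there is a holomorphic map from a punctured disc to $B$ over which the family extends with a singular stable fibre at $t=0$. We use plumbing coordinates, see \cite{Wo90}. The nodes are opened by equations $z_jw_j=t_j$. Each $t_j$ is a positive power of $t$ times a unit, and the remaining moduli are holomorphic in $t$. The geodesics around the nodes have lengths $l_j\sim2\pi^2/\log(1/|t_j|)$. We call them short, and we denote by $\varsigma$ the distance to their union.

\subsubsection{}
Consider the curve $t=\exp(-e^{-\theta})$ for $\theta\to-\infty$. We have $\log l_1=\theta+O(1)$. So there is a sequence of parameters tending to $-\infty$ at which
$$\beta_0:=\max_j\dot l_j/l_j\ge1/2\ .$$

Along the curve $d\log t_j/d\theta=O(\log(1/|t_j|))$, and the derivatives of the remaining moduli tend to zero. Hence the tangent vector is represented by a sum of two Beltrami differentials. The first is uniformly bounded and is supported in the annuli $|t_j|^{3/4}\le|z_j|\le|t_j|^{1/4}$, on which $\varsigma$ is bounded. The second tends to zero uniformly.

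The harmonic representative $\mu$ is obtained from this sum by an integral operator on $\HH$ whose kernel is $O(e^{-2\,{\rm dist}})$. It gives the first variation of the hyperbolic metric \cite{Ah}. Therefore $\dot L_\gamma=\int_\gamma f$ for a function $f$ on the unit tangent bundle with
$$|f|\le C|\mu|\le Ce^{-\varsigma}+o(1)\ .$$
By Cauchy's estimate $f$ is uniformly Lipschitz. We fix $\varsigma_0$ such that, far enough along the sequence, $|f|\le1/4$ wherever $\varsigma\ge\varsigma_0$.

\subsubsection{}
Let $\gamma$ be a primitive closed geodesic which is not short. Consider one of its visits to the region $\varsigma\le\varsigma_0$. Its distance from a short geodesic, in the unit tangent bundle, decays exponentially from both ends of the visit. The mean of $f$ on that short geodesic is at most $\beta_0$. So the visit contributes at least $-C$ to $\int_\gamma(\beta_0-f)$.

After the visit $\gamma$ has to leave the collar. This takes a time of at least $\log(1/l_j)-C$ in the region where $\beta_0-f\ge1/4$. If the $l_j$ are small enough, the visit and this passage together contribute at least $1$. If there is no visit, the integral is at least $L_\gamma/4$.

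Thus $\beta_0L_\gamma-\dot L_\gamma$ has a positive lower bound. It follows that $\beta=\beta_0$ and that the curve is isolated.
\hB

\subsubsection{}
Finally we prove Corollary \ref{galois}. Suppose that $Y$ cannot be defined over $\overline\Q$. Then it is the fibre over a generic point of a family over a smooth irreducible $\overline\Q$-variety $B$ whose map to $\mathcal{M}_{g,n}$ is not constant. For $g\le1$ this moduli space contains no complete curve. So Theorem \ref{algebraic} applies. The generic points have full measure in $B(\C)$ and are conjugate under ${\rm Aut}(\C/\overline\Q)$. Hence some $Y^\sigma$ is deficient.
\hB

\end{document}
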